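\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Eigenvalues and resolvent asymptotics for semiclassical operators with arbitrary double characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{dref}[theo]{Definition}
\newenvironment{proof}{\medskip\noindent{\em Proof:}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\noindent
{\bf Abstract}: We study $h$-pseudodifferential operators whose symbols have a non-negative real part, with no non-degeneracy assumption on their zeros. We show that the norm of the resolvent is given asymptotically, with the exact constant, by a family of second order differential operators with polynomial coefficients. This holds at all small spectral scales above $h^{2-\eps}$ for sectorial symbols and for complex magnetic Schr\"odinger operators, and above $h^{1-\eps}$ in general. For analytic symbols, the rescaled resolvent norms converge, and isolated points of the limiting spectrum give eigenvalue asymptotics. For non-negative analytic symbols, each low lying eigenvalue is either ${\cal O}(h^{2-\eps})$ for all $\eps>0$, or asymptotic to $ch^\alpha$ with $\alpha$ rational. The exponents $2$ and $1$ are optimal.

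\tableofcontents

\section{Introduction}

This work is about the spectrum and the resolvent, close to the origin, of an operator $P=p^w(x,hD_x)$ on $\R^n$ with $\Re p\geq 0$. Suppose first that the zeros of $\Re p$ are finitely many doubly characteristic points, at which the quadratic approximations of $p$ are elliptic along their singular spaces. Hitrik and Pravda-Starov \cite{HP1,HP2}, building on the work of H\'erau, Sj\"ostrand and Stolk \cite{HSS}, showed that these quadratic approximations govern $P$ in discs $D(0,Ch)$. They give the leading terms of the eigenvalues, and away from the eigenvalues the resolvent is ${\cal O}(h^{-1})$.

Our purpose is to find what replaces this harmonic approximation when nothing is assumed about the zeros of $p$. The zero set may be singular and the Hessian may change rank or vanish. The natural spectral scale is then no longer $h$, and low energy states occupy thin curved regions of phase space. For $p\geq0$, Fefferman and Phong \cite{FP81,Fe} determined the bottom of the spectrum up to multiplicative constants and errors ${\cal O}(h^{2-\eps})$. As far as we know, asymptotic formulas have been obtained only under hypotheses which allow the model operators to be written down in advance.

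We shall prove that models always exist, that they are second order differential operators with polynomial coefficients, and that they are reached by conjugations of a purely algebraic kind. For analytic symbols the last fact brings the problem within reach of subanalytic geometry, and this yields asymptotic laws for arbitrary singularities.

\subsection{Some facts about tame unitary operators}

A unitary operator on $L^2(\R^n)$ will be called {\em tame}, of complexity at most $J$, if it is a product of at most $J$ factors, each of which is a metaplectic operator or a multiplication by $e^{if(x)}$, with $f$ a real polynomial of degree at most $J$. Phase space translations are tame. A tame operator $U$ preserves ${\cal S}(\R^n)$. If $A$ is a differential operator with polynomial coefficients, so is $U^*AU$, and its coefficients are polynomials in those of $A$, those of the phases $f$, and the entries of the symplectic matrices.

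Let $S(1)$ be the space of functions on $\R^{2n}$ which are bounded with all derivatives. For $p\in S(1)$, let $T_X$ be the $h$-Weyl quantization of the Taylor polynomial of $p$ of order $M$ at $X$. Then
\begin{equation}\label{taylor}
\|(P-T_X)u\|\leq C_M{\cal R}_X(u),\qquad
{\cal R}_X(u)=\sum_{|\alpha|\leq M+1}h^{\frac{M+1-|\alpha|}{2}}\big\|\big((\cdot-X)^\alpha\big)^w(x,hD_x)u\big\|.
\end{equation}
Indeed, the Taylor remainder at $X+h^{1/2}Y$ is ${\cal O}(h^{(M+1)/2}\langle Y\rangle^{M+1})$, together with all its derivatives in $Y$. Finally, we write
$$
\nu(A)=\inf\{\|Av\|:\ v\in{\cal S}(\R^n),\ \|v\|=1\}.
$$

\subsection{Statement of the main results}

Let $p=p(X;h)$, $0<h\leq1$, be bounded in $S(1)$. We assume that for some bounded open set ${\cal K}\subset\R^{2n}$,
\begin{equation}\label{acc}
\Re p\geq0,\qquad \Re p\geq 1/C\ \text{ outside a fixed compact subset of }{\cal K},
\end{equation}
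and that $\inf|p(\cdot;h)|\to0$ as $h\to0$. For small $z$ and $h$, the operator $P-z$ is Fredholm of index zero, so
$$
\nu(P-z)=\|(P-z)^{-1}\|^{-1},
$$
with the value $0$ at the eigenvalues. We single out two classes of symbols.
\begin{itemize}
\item[(S)] $p=p_0+ihp_1$, with $p_0,p_1$ bounded in $S(1)$, $p_1$ real, and $|\Im p_0|\leq C\Re p_0$.
\item[(M)] $p$ agrees in ${\cal K}$ with a symbol $|\xi-A(x)|^2+W(x)$ which also satisfies (\ref{acc}). Here $A$ is real, $W$ is complex, and both are bounded with all derivatives.
\end{itemize}
Set $\omega=2$ if (S) or (M) holds, and $\omega=1$ otherwise.

Let $\mu=\mu(h)>0$. A {\em localization of $P$ at the scale $\mu$} is a differential operator $Q$ of order at most two, with polynomial coefficients, such that
$$
\mu^{-1}U^*PUv\longrightarrow Qv\quad\text{in }L^2,\qquad v\in{\cal S}(\R^n),
$$
along some sequence $h\to0$, for some tame operators $U=U(h)$ of bounded complexity.

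\begin{theo}\label{th1}
Let $0<\eps\leq1/2$ and $h^{\omega-\eps}\leq\mu(h)\to0$. Then for every $z\in{\bf C}$,
$$
\liminf_{h\to0}\ \mu^{-1}\big\|(P-\mu z)^{-1}\big\|^{-1}=\inf_Q\ \nu(Q-z),
$$
where $Q$ runs over the localizations of $P$ at the scale $\mu$. It suffices to use those whose coefficients have degree at most $\lceil 8/\eps\rceil$.
\end{theo}

For the remaining results we add the following hypothesis.
\begin{itemize}
\item[(A)] The map $h\mapsto p(\cdot;h)\in S(1)$ is continuous, and the restriction of $p$ to ${\cal K}\times(0,1]$ is globally subanalytic.
\end{itemize}
It holds, for a suitable ${\cal K}$, if $p=p_0+hp_1$ with $p_0,p_1$ independent of $h$ and real analytic near the zeros of $\Re p_0$.

\begin{theo}\label{th2}
Assume {\rm (A)}.

{\rm (i)} Either $\|P^{-1}\|^{-1}={\cal O}(h^{\omega-\eps})$ for all $\eps>0$, or there are $c>0$ and a rational $\alpha\in(0,\omega)$ such that $\|P^{-1}\|=(c+o(1))h^{-\alpha}$.

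{\rm (ii)} For every rational $\alpha\in(0,\omega)$ and every $z\in{\bf C}$, the limit
$$
\nu_\alpha(z)=\lim_{h\to0}h^{-\alpha}\big\|(P-h^\alpha z)^{-1}\big\|^{-1}\in[0,+\infty]
$$
exists. It equals $\inf_Q\nu(Q-z)$, taken over the localizations at the scale $h^\alpha$.

{\rm (iii)} Let $\Sigma=\nu_\alpha^{-1}(0)$. On any compact set disjoint from $\Sigma$, the resolvent of $h^{-\alpha}P$ exists and is uniformly bounded for small $h$. If $z_0$ is an isolated point of $\Sigma$, there is an integer $d\geq1$ such that for any sufficiently small disc $D$ centered at $z_0$, and all small $h$, the operator $P$ has exactly $d$ eigenvalues in $h^\alpha D$, counted with algebraic multiplicity. They are of the form $h^\alpha(z_0+o(1))$.
\end{theo}

In the selfadjoint case no isolation is needed.

\begin{theo}\label{th3}
Assume {\rm (A)} and $p\geq0$. Let $\lambda_1(h)\leq\lambda_2(h)\leq\cdots$ be the lowest eigenvalues of $P$. For each $k$, either $\lambda_k(h)={\cal O}(h^{2-\eps})$ for all $\eps>0$, or there are $c_k>0$ and a rational $\alpha_k\in(0,2)$ such that
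$$
\lambda_k(h)=(c_k+o(1))\,h^{\alpha_k}.
$$
\end{theo}

\noindent
{\it Remark.} The values of $\omega$ cannot be improved. Let $n=1$, $r=x^2+\xi^2-1$, and $d(h)={\rm dist}(h^{-1},2{\bf N}+1)$. Since $(r^2)^w=(r^w)^2+h^2$, we find
$$
\nu\big((r^2)^w\big)=h^2(1+d(h)^2),\qquad \nu\big((r^2+ir)^w\big)=h\,d(h)+{\cal O}(h^2).
$$
Thus $h^{-\omega}\nu(P)$ has no limit in either case. These symbols can be brought into $S(1)$ by a modification away from $r=0$. By the argument which opens Subsection \ref{ssend}, this changes $\nu(P)$ only by $o(h^\omega)$.

\medskip
\noindent
{\it Remark.} We obtain leading terms only. For symbols outside (S) and (M), the scale $\mu=h$ is not covered, and the second example shows that further hypotheses, such as those of \cite{HP2}, are needed there. The resolvent estimate of \cite[Theorem 1.2]{HP2} concerns larger scales. For analytic symbols satisfying its assumptions, apply Theorem \ref{th2}(i) to $p-iyh^\beta$, with $y\neq0$ real and $\beta\in(0,1)$ rational. This replaces the upper bound on the resolvent at $iyh^\beta$ by an asymptotic formula.

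\medskip
Let us compare with earlier work. The selfadjoint harmonic approximation is developed in \cite{Si,HS}, and particular degenerate wells are studied in \cite{MR,HM}. In the non-selfadjoint case, Malkov \cite{Ma} has extended the resolvent estimates of \cite{HP1} to dynamical hypotheses with a finite critical set. Arnaiz, Bony and Michel \cite{ABM} treat $-h^2\Delta+iV$ by means of model operators at possibly degenerate critical points of $V$. For sectorial symbols at the scale $\mu=h$, where quadratic models suffice, the prototype of Theorem \ref{th1} is H\"ormander's characterization of hypoellipticity with loss of one derivative \cite{Ho75}. Limits of polynomial models also underlie the theory of maximal hypoellipticity of Helffer and Nourrigat \cite{HN}, completed in \cite{AMY,Mo}. That theory starts from a finite family of vector fields, and no such family is given here.

Two ingredients of the proof are classical. From Fefferman and Phong \cite{FP78,FP81} we take the idea of decomposing phase space, straightening one direction and averaging over it; see \cite{He} for a detailed account in dimension one. From Kohn \cite{Ko} and Oleinik and Radkevich \cite{OR} we take the commutator method for subelliptic estimates. We use them to follow a single quasimode through at most $n$ canonical transformations, with an arbitrarily small loss of accuracy. The transformations are then replaced by tame ones. This reduces the computation of $\|(P-z)^{-1}\|$, to any prescribed accuracy, to a finite-dimensional minimization problem (Proposition \ref{definable}).

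The paper is organized as follows. Section 2 contains the subelliptic estimates, and Section 3 the proof of Theorem \ref{th1}. Theorems \ref{th2} and \ref{th3} are proved in Section 4. The appendix collects what we use about the Weyl calculus and canonical transformations.

\section{Subelliptic estimates in regions of finite type}

We use here the Weyl quantization with $h=1$ and the notation of the appendix. Symbols and sets depend on parameters, and all constants and exponents are uniform in these parameters.

Let $g$ be a constant metric with Planck constant ${\cal O}(\Lambda^{-1})$, $\Lambda\geq1$, and put $S^j=S(\Lambda^j,g)$. A {\em cutoff in} an open set $\Omega$ is a real symbol in $S^0$ whose support is at $g$-distance at least $1/C$ from the complement of $\Omega$. Let $L=\ell^w$ with $\ell\in S(\Lambda^Cw,g)$, where $w\geq1$ is an order function which is bounded on $\Omega$. We assume that in $\Omega$,
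\begin{equation}\label{str}
\ell=\ell_0+ic,\quad \ell_0\in S^2,\quad c\in S^1\text{ real},\qquad 1+|\ell_0|\leq Cb,\quad b:=\Re\ell_0+C_0,
\end{equation}
where $C_0\geq1$ is a constant. Write $E(u)=\|Lu\|+\|u\|$, and call $f\in S^1$ {\em subunit} if $|f|\leq Cb^{1/2}$.

\begin{lemma}\label{energy}
Let $\chi,\psi$ be cutoffs in $\Omega$ with $\psi=1$ on $\supp\chi$. Then $\{\ell,\chi\}$ is subunit and $[L,\chi^w]=-i\{\ell,\chi\}^w+{\cal O}(\Lambda^{-1})$. If $f$ is subunit and $\chi=1$ on $\supp f$, then
\begin{equation}\label{cacc}
\|f^wu\|^2\leq CE(u)\big(\|\psi^wu\|+{\cal O}(\Lambda^{-\infty})\|u\|\big).
\end{equation}
In particular, $E(\chi^wu)\leq CE(u)$.
\end{lemma}

\begin{proof}
Apply (\ref{glaeser}) to $b$ and to $Cb\pm\Im\ell_0$. It shows that the derivatives of $\ell_0$ along $g$-unit vectors are ${\cal O}(\Lambda b^{1/2})$ on $\supp\chi$. Since $\{c,\chi\}\in S^0$, the first assertions follow.

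Let $0\leq\zeta\leq1$ be a cutoff equal to $1$ on $\supp\psi$. Replacing $\ell$ by $\zeta\ell$ changes $\chi^wL$ and $L\chi^w$ by ${\cal O}(\Lambda^{-\infty})$, and makes (\ref{str}) valid everywhere. For this modified operator put $q(u)=\Re(Lu,u)+C_1\|u\|^2$, with $C_1$ large. The Fefferman--Phong inequality gives, for subunit $f$,
\begin{equation}\label{form}
\|u\|^2+\|f^wu\|^2\leq Cq(u),\qquad |(\ell_0^wu,v)|\leq Cq(u)^{1/2}q(v)^{1/2}.
\end{equation}
For the first inequality, treat $\Re f$ and $\Im f$ separately, and use that $f\#f-f^2\in S^0$. Up to errors ${\cal O}(\Lambda^{-\infty})\|u\|^2$, we now have
\begin{align*}
q(\chi^wu)&\leq\|\chi^wLu\|\,\|\chi^wu\|+\big|\big(\psi^wu,[L,\chi^w]^*\chi^wu\big)\big|+C\|\chi^wu\|^2\\
&\leq\|\chi^wLu\|\,\|\chi^wu\|+C\|\psi^wu\|\,q(\chi^wu)^{1/2}+C\|\chi^wu\|^2.
\end{align*}
We absorb $q(\chi^wu)^{1/2}$ and apply (\ref{form}) to $\chi^wu$, which gives (\ref{cacc}). The last assertion follows by taking $f=\{\ell,\chi\}$ and larger cutoffs.
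\end{proof}

Now split the phase space variables as $(s,\sigma,Y)\in\R^k\times\R^k\times\R^{2(n-k)}$, with $\sigma$ dual to $s$ and $|s|=\max|s_j|$. For $K\geq1$, let
$$
g_\Lambda=ds^2+\frac{d\sigma^2}{\Lambda^2}+\frac{dY^2}{K\Lambda}.
$$
We introduce $m=m_0=b+c^2$ and its partial averages
$$
m_j=\int_{[-1,1]^j}m(t,s_{j+1},\dots,s_k,\sigma,Y)\,dt.
$$
Our finite type condition is
\begin{equation}\label{ft}
\sigma_j^2\leq C\big(m_{j-1}+\sigma_1^2+\dots+\sigma_{j-1}^2\big),\qquad 1\leq j\leq k.
\end{equation}

\begin{prop}\label{sub}
Let $g=g_\Lambda$ and $\Omega=\{|s|<R\}\times\Omega_0$ with $R>1$. Assume that in $\Omega$ we have {\rm(\ref{str})}, {\rm(\ref{ft})},
$$
|\sigma|\leq C\Lambda,\qquad\Lambda^2\leq C(m_k+|\sigma|^2),
$$
and $\partial_s^\alpha m\in S^0$ for $|\alpha|=2N$, where $N$ is fixed. If $\chi$ is a cutoff in $\Omega$, there is $\theta>0$ such that
$$
\|\chi^wu\|\leq C\Lambda^{-\theta}E(u).
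$$
\end{prop}

\begin{proof}
Choose an open set $\Omega'$ in which $\chi$ is a cutoff, and a cutoff $0\leq\zeta\leq1$ in $\Omega$ equal to $1$ on $\Omega'$. By Lemma \ref{energy}, it is enough to prove the estimate with $\zeta\ell$ in place of $\ell$. Then (\ref{form}) holds, $q(u)\leq CE(u)\|u\|$, and $E(f^wu)\leq CE(u)$ for all $f\in S^0$.

Let ${\cal A}$ be the algebra of real symbols of class $S^0$ in $\Omega'$. Let ${\cal J}$ consist of those $f\in{\cal A}$ such that, for each cutoff $\chi$ in $\Omega'$, we have $\|(\chi f)^wu\|\leq C\Lambda^{-\theta}E(u)$ for some $\theta>0$. We must show that $1\in{\cal J}$.

\smallskip
{\em Step 1: ${\cal J}$ is a radical ideal.} Let $f\in{\cal A}$ and $f_1,\dots,f_l\in{\cal J}$. Suppose that for some $r\geq1$,
$$
|f|^r\leq C\Big(\Lambda^{-1}+\sum|f_i|\Big)
$$
on the support of each cutoff. Then $f\in{\cal J}$. Indeed, for $0<\eta<1$ we have $(\chi f)^2\leq\eta^2+C\eta^{-2r}(\Lambda^{-2}+\sum(\chi f_i)^2)$. The sharp G\aa rding inequality gives
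$$
\|(\chi f)^wu\|^2\leq\eta^2\|u\|^2+C\eta^{-2r}\Big(\Lambda^{-1}\|u\|^2+\sum\|(\chi f_i)^wu\|^2\Big),
$$
and we take for $\eta$ a small negative power of $\Lambda$.

\smallskip
{\em Step 2: brackets.} Let ${\cal D}$ be the set of $f\in{\cal J}$ with $\Lambda\{f,{\cal J}\}\subset{\cal J}$. By the Leibniz and Jacobi identities, ${\cal D}$ is an ideal of ${\cal A}$, closed under $\Lambda\{\cdot,\cdot\}$. It contains the real symbols of class $S^{-1}$. We claim that $a/\Lambda\in{\cal D}$ if $a$ is real and subunit, or if $a=c$. In both cases (\ref{form}) and the identity $ic^w=L-\ell_0^w$ give
\begin{equation}\label{drift}
|(a^wv,v')|\leq CE(v)\,E(v')^{1/2}\|v'\|^{1/2}.
\end{equation}
With $v=u$ and $v'=a^wu$, this yields $\|a^wu\|\leq C\Lambda^{1/2}E(u)$, so $a/\Lambda\in{\cal J}$. Next, let $\psi$ be an element of ${\cal J}$ multiplied by a cutoff, with exponent $\theta\leq1$, and let $r=\{a,\psi\}\in S^0$. Expanding the commutator and using (\ref{drift}), we get
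\begin{align*}
\|r^wu\|^2&\leq|(a^wr^wu,\psi^wu)|+|(a^wu,\psi^wr^wu)|+C\Lambda^{-2}\|u\|^2\\
&\leq C\Lambda^{-\theta/2}E(u)^2.
\end{align*}
This proves the claim.

\smallskip
{\em Step 3: square roots.} Let $\partial_\iota$ denote the derivatives along a $g$-orthonormal basis. Let ${\cal G}$ be the ideal of all $G\in{\cal D}$ with $\partial_\iota G\in{\cal D}$ for every $\iota$. It contains the real symbols of class $S^{-1}$ and the squares of elements of ${\cal D}$. It also contains $b/\Lambda^2$, since $b/\Lambda$ and $\partial_\iota b/\Lambda$ are subunit. Hence $m/\Lambda^2\in{\cal G}$. We claim that
\begin{equation}\label{root}
f\in{\cal A},\quad G\in{\cal G},\quad f^2\leq CG\qquad\Longrightarrow\qquad f\in{\cal D}.
\end{equation}
Step 1 gives $f\in{\cal J}$. Let $\psi\in{\cal J}$, and let $V=\Lambda H_\psi=\sum V_\iota\partial_\iota$, so that $V_\iota\in{\cal A}$. Then
$$
G''(V,V)=\sum V_\iota\,\Lambda\{\psi,\partial_\iota G\}\in{\cal J}.
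$$
The second inequality in (\ref{glaeser}), applied to $CG-f^2$, gives
$$
(Vf)^2\leq C\big(|G''(V,V)|+G^{1/2}\big).
$$
By Step 1, $Vf\in{\cal J}$, and (\ref{root}) follows.

\smallskip
{\em Step 4: induction.} Let $1\leq j\leq k+1$, and suppose that $\sigma_i/\Lambda\in{\cal D}$ for $i<j$. Then $\partial_{s_i}=\{\sigma_i,\cdot\}$ preserves ${\cal D}$, and hence ${\cal G}$. By Taylor's formula, $m_{j-1}$ is, modulo $S^0$, a combination of derivatives of $m$ in $s_1,\dots,s_{j-1}$, with coefficients polynomial in $s$. Therefore
$$
G_j=\Lambda^{-2}\big(m_{j-1}+\sigma_1^2+\dots+\sigma_{j-1}^2\big)\in{\cal G}.
$$
If $j\leq k$, (\ref{ft}) and (\ref{root}) give $\sigma_j/\Lambda\in{\cal D}$. Finally $1\leq CG_{k+1}$, so $1\in{\cal J}$.
\end{proof}

\section{Localization of quasimodes}

Fix $0<\eps\leq1/2$, and put $N=\lceil8/\eps\rceil$, $M=8N+8$ and $K=h^{-\eps/2}$. In this section $h$ tends to $0$ along a sequence, and we pass to subsequences freely. Vectors and operators of norm ${\cal O}(K^{-\infty})$ are called negligible. The goal is the following result.

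\begin{prop}\label{key}
Let $h^{\omega-\eps}\leq\mu\to0$, $z/\mu\to z_0$, and $\nu(P-z)/\mu\to\nu_0<\infty$. Let $\delta>0$. Along a subsequence, there are points $X=X(h)\in{\cal K}$, tame operators $U=U(h)$ of bounded complexity, and a differential operator $Q$ of order at most two, with polynomial coefficients of degree at most $N$, such that:
\begin{itemize}
\item[\rm(i)] the components of $U^*\big((x,hD_x)-X\big)U$ have coefficients ${\cal O}(h^{\eps/16})$;
\item[\rm(ii)] $\mu^{-1}U^*PUv\to Qv$ for all $v\in{\cal S}(\R^n)$;
\item[\rm(iii)] $\nu(Q-z_0)\leq\nu_0+\delta$.
\end{itemize}
\end{prop}

By our choice of $M$, property (i) implies that for fixed $v\in{\cal S}(\R^n)$,
\begin{equation}\label{rem}
{\cal R}_X(Uv)={\cal O}(h^4)=o(\mu).
\end{equation}

\subsection{Symbols of rank $k$}

With the splitting $(s,\sigma,Y)$ of Section 2, set
$$
B_\tau(R,r)=\{|s|\leq R,\ |\sigma|\leq r\tau,\ |Y|\leq r(K\tau)^{1/2}\}.
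$$

\begin{dref}\label{def}
Let $K^{1/8}/C\leq\tau\leq CK^{N/2}$. We say that $\ell=\ell_0+ic$ has rank $k$ and level $\tau$ if, for every fixed $R$ and all large $K$, the following hold in $B_\tau(R,3)$, with constants depending on $R$: the condition {\rm(\ref{str})} for $\Lambda=\tau$ and $g=g_\tau$, the condition {\rm(\ref{ft})}, and
\begin{equation}\label{crude}
\partial_s^\alpha\ell_0,\ \partial_s^\alpha c\in S(K^{N-|\alpha|},g_\tau)\quad\text{for all }\alpha.
\end{equation}
A state is a unit vector which equals $\chi^wv$ up to a negligible error, where $\|v\|\leq K^C$ and $\chi\in S(1,g_\tau)$ is supported in $B_\tau(R,1)$ for some fixed $R$.
\end{dref}

Given a state $u$, we put $L=(\zeta\ell)^w$, where $\zeta\in S(1,g_\tau)$ is supported in $B_\tau(R+4,3)$ and equals $1$ on $B_\tau(R+3,5/2)$. Up to a negligible error, $Lu$ does not depend on this choice. Likewise, any symbol of class $S(K^C,g_{K^{1/8}})$ which is applied to $u$ may be multiplied by a cutoff equal to $1$ on $B_\tau(R,1)$. We shall do so without further comment.

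Put $\overline m(Y)=m_k(0,Y)$, the average at $\sigma=0$, and
$$
T(\sigma,Y)=\big(K^{1/4}+|\sigma|^2+\overline m(Y)+K^2|\overline m''(Y)|^2\big)^{1/2}\leq C\tau.
$$

\begin{lemma}\label{size}
{\rm (a)} In $B_\tau(R,5/2)$ we have $m\leq C(\overline m+|\sigma|^2)\leq C'(m_k+|\sigma|^2)$.

{\rm (b)} Let $1\leq t\leq C\tau$. Consider a subset of $B_\tau(R,3)$ which is the product of $\{|s|\leq R\}$ and a $g_t$-ball of fixed radius in $(\sigma,Y)$. If $m\leq Ct^2$ on this set, then $\ell_0\in S(t^2,g_t)$ and $c\in S(t,g_t)$ there. The same holds with $Y$ frozen.

{\rm (c)} There is $\delta_0>0$, independent of $R$, with the following property. Let $(0,\sigma_0,Y_0)\in B_\tau(R,2)$ and $t=T(\sigma_0,Y_0)$. For $|s|\leq R$ and $(\sigma,Y)$ at $g_t$-distance at most $\delta_0$ from $(\sigma_0,Y_0)$, we have
$$
t/2\leq T\leq2t,\qquad T,\,c\in S(t,g_t),\qquad \overline m,\,\ell_0\in S(t^2,g_t).
$$
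\end{lemma}

\begin{proof}
(a) We have $1/C\leq m\leq C\tau^2$ and $\partial_\sigma^2m={\cal O}(1)$. By (\ref{glaeser}), $m^{1/2}$ is uniformly Lipschitz in $\sigma$, so it is enough to consider $\sigma=0$. By (\ref{crude}), $m$ differs by ${\cal O}(1)$ from a polynomial in $s$ of degree less than $2N$. The claim follows from the equivalence of norms on such polynomials.

(b) We have $|\ell_0|\leq Ct^2$ and $|c|\leq Ct$. Consider a derivative $\partial_s^\alpha\partial_\sigma^\beta\partial_Y^\gamma$ of order at least $N+4$, normalized with respect to $g_t$. If $|\alpha|\geq N$, it is ${\cal O}(1)$ by (\ref{crude}). Otherwise $|\beta|+|\gamma|/2\geq2$, so passing from $g_\tau$ to $g_t$ gains a factor ${\cal O}((t/\tau)^2)$. The required bounds thus hold for all derivatives of high order, and for the others by interpolation.

(c) Consider
\begin{equation}\label{F}
F(W)=t^{-2}\,\overline m\big(Y_0+(Kt)^{1/2}W\big)
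\end{equation}
on a small fixed ball. We have $F\geq0$, $F(0)\leq1$ and $|F''(0)|\leq1$, and the derivatives of order $j\geq4$ are ${\cal O}((t/\tau)^{j/2-2})={\cal O}(1)$. Taylor's formula bounds $F(W)+F(-W)$, and hence $F$. By interpolation, $F$ is bounded in $C^\infty$. This gives the assertions on $\overline m$ and $T$, and the others follow from (a) and (b).
\end{proof}

The next lemma selects one piece of a quasimode.

\begin{lemma}\label{select}
Let $\phi_j$ be real symbols, at most $K^C$ in number, with $\sum\phi_j^2\leq1$. Assume that the sums $\phi=\sum\pm\phi_j$ are bounded in $S(1,g)$, where $g$ has Planck constant ${\cal O}(K^{-1/8})$. Suppose that $\|u\|=1$, $\|Lu\|={\cal O}(1)$, $(1-\sum\phi_j^2)^wu\to0$, and $\|[L,\phi^w]u\|\leq\beta$ for all choices of signs. Then for some $j$,
$$
\|\phi_j^wu\|\geq K^{-C'},\qquad\|L\phi_j^wu\|\leq\big(\|Lu\|+\beta+o(1)\big)\|\phi_j^wu\|.
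$$
\end{lemma}

\begin{proof}
Averaging over the signs gives $\sum\|\phi_j^wv\|^2=((\sum\phi_j^2)^wv,v)+o(1)\|v\|^2$ and $\sum\|[L,\phi_j^w]u\|^2\leq\beta^2$. Hence
$$
\sum\|\phi_j^wu\|^2=1+o(1),\qquad\Big(\sum\|L\phi_j^wu\|^2\Big)^{1/2}\leq\|Lu\|+\beta+o(1).
$$
For large $C'$, the indices with $\|\phi_j^wu\|<K^{-C'}$ contribute $o(1)$ to the first sum.
\end{proof}

\subsection{Raising the rank}

\begin{prop}\label{raise}
Let $\ell$ have rank $k$ and level $\tau$, let $u$ be a state with $\|Lu\|={\cal O}(1)$, and let $\delta>0$. Along a subsequence, there is a symbol $\ell'$, with a state $u'$, such that $\|L'u'\|\leq\|Lu\|+\delta$ and one of the following holds.

{\rm (a)} $\ell'$ is a translate of $\ell$ in $Y$, and has rank $k$ and level ${\cal O}(K^{1/8})$.

{\rm (b)} $k<n$, and $\ell'=\ell\circ\Psi$ has rank $k+1$ and level comparable to some $t\leq C\tau$. With $\rho=(Kt)^{1/2}$, the map $\Psi$ has the form
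\begin{equation}\label{Psi}
\Psi(s,s_{k+1},\sigma,\sigma_{k+1},Y')=\Big(s,\ \sigma,\ Y_0+\rho\,\kappa\Big(\frac{s_{k+1}}K,\frac{\sigma_{k+1}}t,\frac{Y'}\rho\Big)\Big),
\end{equation}
where $\kappa$ is canonical with bounded derivatives. Moreover, $\ell\in S(t^2,g_t)$ in the image of the boxes on which $\ell'$ is defined.
\end{prop}

\begin{proof}
We use small constants $\delta_1\ll\eta\ll\gamma\ll\delta_0$, chosen from right to left.

\smallskip
{\em Step 1: a partition of unity.} By Lemma \ref{size}(c), the function $T(0,Y)$ defines a slowly varying metric. Hence there is a partition $\sum\varphi_j(Y)^2=1$ on $|Y|\leq2(K\tau)^{1/2}$, with $\sum\varphi_j^2\leq1$ everywhere and with bounded overlap of the supports, such that
$$
\supp\varphi_j\subset\{|Y-Y_j|\leq\delta_1(Kt_j)^{1/2}\},\qquad\varphi_j\in S(1,g_{t_j}),\qquad t_j=T(0,Y_j).
$$
There are at most $K^C$ indices. Keep only those with $\overline m(Y_j)\leq\eta^2t_j^2$, and put
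$$
\phi_j=\varphi_j(Y)\,\beta\big(\sigma/(\eta t_j)\big).
$$
Here $0\leq\beta\leq1$ equals $1$ on the unit ball and is supported in the ball of radius $2$. On $\supp\phi_j$, $T$ is comparable to $t_j$. Within $B_\tau(R,2)$, both $1-\sum\phi_j^2$ and the $\partial_\sigma\phi_j$ are supported in
$$
{\cal F}=\{|\sigma|^2+\overline m\geq T^2/C\},
$$
for some constant $C$.

Let $\Lambda$ be a dyadic number between $K^{1/8}/C$ and $C\tau$. By Lemma \ref{size}, Lemma \ref{energy} applies with $g=g_\Lambda$ in a small $g_\Lambda$-neighborhood of the region where $T$ is comparable to $\Lambda$. Proposition \ref{sub} applies in such a neighborhood of the intersection of this region with ${\cal F}$. Decomposing $1-\sum\phi_j^2$ dyadically in $T$, we obtain
$$
\Big\|\Big(1-\sum\phi_j^2\Big)^wu\Big\|\leq C\sum_\Lambda\Lambda^{-\theta}\to0.
$$

Let $\phi_\Lambda$ be the sum of the $\pm\phi_j$ with $\Lambda\leq t_j<2\Lambda$, and write $\{\ell,\phi_\Lambda\}=f_1+f_2$, where $f_1$ is the bracket in the variables $Y$. The Planck constant of $g_\Lambda$ in these variables is $(K\Lambda)^{-1}$. Thus $Kf_1$ is subunit, and $\|f_1^wu\|\leq C/K$. The symbol $f_2=-\partial_s\ell\cdot\partial_\sigma\phi_\Lambda$ is subunit and supported in ${\cal F}$. So (\ref{cacc}) and Proposition \ref{sub} give $\|f_2^wu\|^2\leq C\Lambda^{-\theta}$. Summing over the ${\cal O}(\log K)$ values of $\Lambda$, we get $[L,\sum\pm\phi_j^w]u\to0$, uniformly in the signs.

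Lemma \ref{select} now provides an index $j$ and a unit vector $u_1$, proportional to $\phi_j^wu$, with $\|Lu_1\|\leq\|Lu\|+o(1)$. Write $t=t_j$, $Y_0=Y_j$, $\rho=(Kt)^{1/2}$ and $\tau'=\gamma t$.

If $t\leq2K^{1/8}$, translate $Y_0$ to the origin. By Lemma \ref{size}(c) the symbol has rank $k$ and level $\tau'$, and $u_1$ is a state. This is case (a).

\smallskip
{\em Step 2: straightening.} Suppose that $t>2K^{1/8}$. Then $k<n$, and the function $F$ in (\ref{F}) satisfies $F(0)\leq\eta^2$ and $|F''(0)|\geq1/2$. Choose a coordinate derivative $f$ of $F$ with $|\nabla f(0)|\geq1/C$. By (\ref{glaeser}), $f^2\leq CF$ near $0$, and in particular $|f(0)|\leq C\eta$.

Lemma \ref{straight} gives a canonical map $\kappa_0$, fixing $0$, with $f\circ\kappa_0=f(0)+\xi_1$ on a ball independent of $\gamma,\eta,\delta_1$. Write $Y=Y_0+\rho\kappa_0(x_1,\xi_1,W')$ and introduce
$$
s_{k+1}=Kx_1,\qquad\sigma_{k+1}=t(\xi_1+f(0)),\qquad Y'=\rho W'.
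$$
These are symplectic coordinates, because $Kt=\rho^2$. Let $\ell'$ be the symbol $\ell$ in the new coordinates. By Lemma \ref{size}(a),
$$
\sigma_{k+1}^2\leq Ct^2F=C\overline m\leq C(m_k+|\sigma|^2).
$$
This is (\ref{ft}) for the index $k+1$. The other inequalities in (\ref{ft}) are unaffected by a change of variables in $Y$. Each derivative in $s_{k+1}$ gains a factor $K^{-1}$, so (\ref{crude}) persists. By Lemma \ref{size}(c), $\ell'$ has rank $k+1$ and level $\tau'$. This remains true, uniformly, after any translation in $s_{k+1}$ by ${\cal O}(\delta_1K)$.

Conjugate by the unitary operator of Lemma \ref{straight}, with $\hbar=\rho^{-2}$, and by the translations and dilations used above. After cutting $\ell$ off to the region of Lemma \ref{size}(c), the error in Egorov's theorem is ${\cal O}(t^2\rho^{-4})={\cal O}(K^{-2})$. We obtain a unit vector $u_2$ with $\|L'u_2\|\leq\|Lu\|+o(1)$. It satisfies the conditions for a state, except that $s_{k+1}$ ranges over $|s_{k+1}|\leq C\delta_1K$.

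\smallskip
{\em Step 3: localization in $s_{k+1}$.} Take a partition $\sum_j\vartheta(s_{k+1}/R_1-j)^2=1$ with $\vartheta\in C_0^\infty(\R)$. If $\phi$ is a signed sum of its terms, then $R_1\{\ell',\phi\}$ is subunit, uniformly for $R_1\geq1$. By Lemma \ref{energy},
$$
\|[L',\phi^w]u_2\|\leq C/R_1+o(1),
$$
with $C$ independent of $R_1$. Fix $R_1$ with $C/R_1<\delta/2$. Lemma \ref{select} and a translation in $s_{k+1}$ give the state $u'$. This is case (b).
\end{proof}

\subsection{The lowest level}

\begin{prop}\label{bottom}
Let $\ell$ have rank $k$ and level $\tau\leq CK^{1/8}$, and let $u$ be a state with $\limsup\|Lu\|\leq\nu_1<\infty$. Along a subsequence, there are points $Y_*$ with $|Y_*|\leq2(K\tau)^{1/2}$ such that
$$
\ell(s,\sigma,Y_*)\longrightarrow\pi(s,\sigma)\quad\text{in }C^\infty(\R^{2k}).
$$
The limit is a polynomial of degree at most $N$ in $s$ and at most $2$ in $\sigma$, and $\nu(\pi^w)\leq\nu_1$.
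\end{prop}

\begin{proof}
We first freeze $Y$. Let $L_Y$ be the operator on $L^2(\R^k)$ with symbol $(\zeta\ell)(\cdot,\cdot,Y)$. Its derivatives in $Y$ of positive order have norm ${\cal O}(\tau^2(K\tau)^{-1/2})={\cal O}(K^{-5/16})$. Let $u_Y\in L^2(\R^k)$ be the partial scalar product of $u$ with the Gaussian wave packet $e_Y$ centered at $Y$, normalized so that $\int\|u_Y\|^2dY=1$. The operator-valued kernel $((L-L_Y)e_{Y'},e_Y)$ is ${\cal O}(K^{-5/16}\langle Y-Y'\rangle^{-\infty})$. Schur's lemma gives
$$
\int\|L_Yu_Y\|^2\,dY\leq\nu_1^2+o(1).
$$
The region $|Y|\geq2(K\tau)^{1/2}$ carries negligible mass. Hence there is $Y_*$ outside this region with $\|u_{Y_*}\|\geq K^{-C}$, such that $v=u_{Y_*}/\|u_{Y_*}\|$ satisfies $\|L_{Y_*}v\|\leq\nu_1+o(1)$. Up to negligible errors, $v$ is localized to $|s|\leq R$, $|\sigma|\leq\tau$. From now on we work on $\R^k$ and write $L=L_{Y_*}$.

Put $\lambda=(\overline m(Y_*)+|\sigma|^2)^{1/2}$, and let $1\leq\Lambda\leq C\tau$. Apply Lemma \ref{size}(a), and then (b) with $t=\max(\lambda,\Lambda)$. We find that $\zeta\ell\in S(\Lambda^2w,g_\Lambda)$ with $w=(1+\lambda/\Lambda)^2$. Moreover, Lemma \ref{energy} applies where $\lambda\leq C\Lambda$, and Proposition \ref{sub} applies where $\lambda$ is comparable to $\Lambda$.

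Let $\chi=\chi_1(s)\beta(\lambda/\Lambda_0)$, with $\beta$ as before and $\Lambda_0$ large and fixed. Here $\chi_1$ takes values in $[0,1]$, equals $1$ for $|s|\leq R+1$, and vanishes for $|s|\geq R+2$. Summing over dyadic $\Lambda\geq\Lambda_0$, we get
$$
\|v-\chi^wv\|\leq C\Lambda_0^{-\theta}+o(1),
$$
with $C$ independent of $\Lambda_0$. Since $\chi=0$ when $\overline m(Y_*)>4\Lambda_0^2$, this shows that $\overline m(Y_*)$ is bounded. Therefore $\ell(\cdot,\cdot,Y_*)$ is bounded in $C^\infty$ on every compact set, and a subsequence converges to some $\pi$. Derivatives of order $3$ in $\sigma$ are ${\cal O}(\tau^{-1})$, and those of order $N+1$ in $s$ are ${\cal O}(K^{-1})$. So $\pi$ is a polynomial of the stated form.

The symbol $\{\ell,\chi\}$ is the sum of two subunit symbols. One is supported where $\lambda$ is comparable to $\Lambda_0$, and the other where $|s|\geq R+1$. By (\ref{cacc}) and Proposition \ref{sub}, $\|[L,\chi^w]v\|\leq C\Lambda_0^{-\theta/2}+o(1)$, after decreasing $\theta$ if necessary.

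Let $v'=\chi_2(s)\chi^wv$, where $\chi_2\in C_0^\infty(\{|s|<R+3\})$ equals $1$ near $\supp\chi_1$. The factor $\chi_2$ changes $\chi^wv$ and $L\chi^wv$ by ${\cal O}(\Lambda_0^{-\infty})$. Thus
$$
\|v'\|\geq1-C\Lambda_0^{-\theta}-o(1),\qquad\|Lv'\|\leq\nu_1+C\Lambda_0^{-\theta/2}+o(1).
$$
For fixed $\Lambda_0$ the functions $v'$ are bounded in $C_0^\infty$, and the symbols of $L$ are bounded in $S^2_{1,0}$. Along a subsequence, $v'\to v_\infty$ in $C_0^\infty$ and $Lv'\to\pi^wv_\infty$. Letting $\Lambda_0\to\infty$ gives $\nu(\pi^w)\leq\nu_1$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th1}}\label{ssend}

We now prove Proposition \ref{key}. Choose unit vectors $u$ with $\|(P-z)u\|=(\nu_0+o(1))\mu$. Let $\chi\in C_0^\infty({\cal K};[0,1])$ equal $1$ near the compact set in (\ref{acc}). By ellipticity, $u$ is microlocally ${\cal O}(\mu)$ away from that set. Hence $\|\chi^wu\|\to1$ and $\|[P,\chi^w]u\|={\cal O}(h\mu)$, for the $h$-quantization. We may therefore replace $u$ by $\chi^wu$, normalized.

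\medskip
\noindent
{\em The case when {\rm (S)} holds or $\mu\geq h^{1-\eps}$.} A dilation transforms $(P-z)/\mu$ into the operator with Weyl symbol
$$
\ell(Y)=\mu^{-1}\big(p(h^{1/2}Y)-z\big).
$$
We take $c=hp_1/\mu$ if (S) holds, and $c=\Im p/\mu$ otherwise. Then $\ell$ has rank $0$ and level $\tau=C/(hK)$, since $\mu^{-1}\leq\tau^2$ and $c\in S(\tau,g_\tau)$. For $C$ large, $u$ is a state.

Apply Proposition \ref{raise} repeatedly, with $\delta/(n+1)$ in place of $\delta$, until case (a) occurs, and then apply Proposition \ref{bottom}. We obtain symbols $\ell^0=\ell,\ \ell^1,\dots,\ell^k$ with $\ell^{i+1}=\ell^i\circ\Psi_i$, a point $(0,0,Y_*)$, and a polynomial $\pi$ with $\nu(\pi^w)\leq\nu_0+\delta$. We let $\pi^w$ act in the first $k$ variables on $\R^n$ and put $Q=\pi^w+z_0$. Then (iii) holds. It remains to construct $U$.

Move the origin of the last coordinate system to $(0,0,Y_*)$, and the origin of each earlier one to the image of this point. Let $X$ be the resulting point of the original phase space. Since $p(X)-z={\cal O}(\mu)$, we have $X\in{\cal K}$. Each $\Psi_i$ now has the form (\ref{Psi}) with $Y_0=0$, parameters $t_i$ and $\rho_i$, and a map $\kappa_i$ fixing $0$. Let $t_k$ be the last level, and $\rho_k=(Kt_k)^{1/2}$. We have $K^{1/8}/C\leq t_{i+1}\leq Ct_i$. Call
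$$
Z_i=(s/K,\ \sigma/t_i,\ Y/\rho_i)
$$
the small variables of stage $i$. Let $f_i$ be the Taylor polynomial of $\ell^i$ of order $M$ at the origin. Its coefficients are ${\cal O}(t_i^2)$ in the variables $(s,\sigma,Y/\rho_i)$. By (\ref{crude}), they are ${\cal O}(K^N)$ in the variables $Z_i$.

Apply Lemma \ref{tame} to $\kappa_i$, with $\hbar=\rho_i^{-2}$. We obtain a polynomial map $\widehat\Psi_i$ with the same jet of order $M$ as $\Psi_i$, and a tame operator $V_i$ which quantizes it. Under $\widehat\Psi_i$, the components of $Z_i$ become polynomials in $Z_{i+1}$ with bounded coefficients and no constant term. Conjugation by $V_i$ gives the same polynomials, up to coefficients ${\cal O}(\rho_i^{-4})$.

In the final variables $(s,\sigma,Y)$, the components of $Z_k$ have coefficients ${\cal O}(K^{-1/8})$. A Weyl monomial is a symmetrized product of its factors. Descending induction on $i$ therefore gives
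\begin{equation}\label{small}
(V_i\cdots V_{k-1})^*\,Z_i^w\,(V_i\cdots V_{k-1})\ \text{ has coefficients }{\cal O}(K^{-1/8}).
\end{equation}
Lemma \ref{tame} also gives
$$
V_i^*f_i^wV_i=(f_{i+1}+r_i+e_i)^w.
$$
Here $r_i=f_i\circ\widehat\Psi_i-f_{i+1}$ vanishes to order $M+1$ at the origin, and has coefficients ${\cal O}(K^N)$ in $Z_{i+1}$. The polynomial $e_i$ has coefficients ${\cal O}(t_i^2\rho_i^{-4})={\cal O}(K^{-2})$ in $(s,\sigma,Z_{i+1})$. The remaining conjugations do not affect the variables $(s,\sigma)$ already introduced. By (\ref{small}), they turn $r_i^w$ and $e_i^w$ into operators with coefficients ${\cal O}(K^{N-M/8})$ and ${\cal O}(K^{-2})$. Both tend to $0$.

Finally $f_k\to\pi$, since the derivatives of $\ell^k$ involving $Y$ are ${\cal O}(K^{-5/16})$. Let $U$ be the product of the initial dilation, the translation to $X$, and $V_0\cdots V_{k-1}$. We have shown that the coefficients of $\mu^{-1}U^*(T_X-z)U$ converge to those of $\pi^w$. Property (i) follows from (\ref{small}) with $i=0$, because $h^{1/2}\rho_0={\cal O}(1)$. Property (ii) then follows from (\ref{taylor}) and (\ref{rem}).

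\medskip
\noindent
{\em The case when {\rm (M)} holds and $\mu\leq h^{1-\eps}$.} On $u$, the operator $P$ agrees with $(hD_x-A)^2+W$ up to a negligible error. Hence $\|(hD_x-A)u\|^2\leq C\mu$. Put $r=h/\mu^{1/2}\leq1/K$. The commutator of this operator with a function of $x$ varying on the scale $Rr$ maps $u$ to a vector of norm ${\cal O}(\mu/R)$. By Lemma \ref{select} we may assume, at the price of replacing $\nu_0$ by $\nu_0+\delta/2$, that $u$ is supported in $|x-x_0|\leq Rr$ for some fixed $R$.

Take $x_0=0$. Let $A^M$ be the Taylor polynomial of $A$ of order $M$, and set
$$
f(x)=\sum_{j=1}^n\int_0^{x_j}A_j^M(0,\dots,0,t,x_{j+1},\dots,x_n)\,dt.
$$
Then $A_j^M-\partial_jf$ vanishes when $x_1=\dots=x_{j-1}=0$. Let $U$ be the dilation $x=rs$, followed by multiplication by $e^{if/h}$. It transforms $((hD_x-A)^2+W-z)/\mu$ into the operator with symbol
$$
\ell=|\sigma-a(s)|^2+\mu^{-1}(W(rs)-z),\qquad a(s)=\mu^{-1/2}(A-\nabla f)(rs).
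$$
With $c=\Im W(rs)/\mu$, this symbol has rank $n$ and level $h^{-2}$, and $U^*u$ is a state. To check (\ref{ft}), regard $\sigma_j-a_j(s)$ as a function of $s_1,\dots,s_{j-1}$. Up to a bounded error, it is a polynomial of degree at most $M$ whose value at the origin is $\sigma_j$.

Only case (a) of Proposition \ref{raise} can occur, and Proposition \ref{bottom} gives $\ell\to\pi$. So (iii) holds with $Q=\pi^w+z_0$. Since $W(x_0)={\cal O}(\mu)$, the point $X=(x_0,A(x_0))$ lies in ${\cal K}$. Property (i) holds because $r$ and $\mu^{1/2}$ are ${\cal O}(h^{\eps/16})$. The symbol of $\mu^{-1}U^*(T_X-z)U$ is a polynomial of bounded degree, which differs from $\ell$ by $o(1)$ on compact sets. So (ii) follows as before. This completes the proof of Proposition \ref{key}.

\medskip
Theorem \ref{th1} follows. The definition of a localization gives $\liminf\mu^{-1}\nu(P-\mu z)\leq\nu(Q-z)$ for every $Q$. Proposition \ref{key}, applied along a sequence realizing the lower limit, gives the opposite inequality for the infimum.

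\section{Proof of Theorems \ref{th2} and \ref{th3}}

We use the following properties of globally subanalytic sets and functions \cite{vdD,DM}. They are stable under Boolean operations, projections, composition, differentiation and taking infima. Such a function of $h>0$ either vanishes for small $h$, or is asymptotic to $ch^\alpha$ with $c\neq0$ and $\alpha$ rational. For small $h$, a globally subanalytic family of compact subsets of $\R$ consists of a fixed number of disjoint closed intervals, whose endpoints are continuous globally subanalytic functions of $h$.

Write $\nu(z,h)=\nu(P-z)$.

\begin{prop}\label{definable}
Assume {\rm (A)}, and let $0<\eps\leq1/2$ and $\delta>0$. There is a globally subanalytic function $F(z,h)$ such that, for $|z|+h$ small,
\begin{equation}\label{approx}
\nu(z,h)\leq F(z,h)\leq\nu(z,h)+\delta\big(\nu(z,h)+|z|+h^{\omega-\eps}\big).
\end{equation}
\end{prop}

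\begin{proof}
Choose a sequence $(v_i)$ which is dense, for the topology of ${\cal S}(\R^n)$, among the Schwartz functions of $L^2$ norm one. With $M$ as in Section 3, define
$$
F_J(z,h)=\inf\big\{\|(T_X-z)Uv_i\|+C_M{\cal R}_X(Uv_i)\big\}.
$$
The infimum is over $X\in{\cal K}$, $i\leq J$, and tame $U$ of complexity at most $J$. By (\ref{taylor}), $F_J\geq\nu$. The square of each norm in this expression is a polynomial in $h$, $\Re z$, $\Im z$, $X$, the Taylor coefficients of $p$ at $X$, and the parameters of $U$. Its coefficients are given by finitely many moments of $v_i$. Hence $F_J$ is globally subanalytic.

Suppose that no $F_J$ satisfies the upper bound in (\ref{approx}) for $|z|+h$ small. Then there is a sequence $(z_J,h_J)\to0$ along which
$$
F_J>\nu+\delta\mu,\qquad\mu:=\nu+|z|+h^{\omega-\eps}.
$$
Testing $P$ on coherent states gives $\nu\leq\inf|p|+|z|+{\cal O}(h^{1/2})$, so $\mu\to0$. Along a subsequence, $z/\mu\to z_0$ and $\nu/\mu\to\nu_0$. Apply Proposition \ref{key} with $\delta/4$, and choose $i$ with $\|(Q-z_0)v_i\|\leq\nu_0+\delta/2$. For large $J$, the resulting $X$, $U$ and $v_i$ are admissible in the definition of $F_J$. By (ii) and (\ref{rem}), $\limsup F_J/\mu\leq\nu_0+\delta/2$. This is a contradiction.
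\end{proof}

We also need that the eigenvalues near $0$, with their multiplicities, depend continuously on $h$ for small $h>0$. Choose $\chi\in C_0^\infty$ with $\Re p+\chi\geq1/C$, and let $G(z)=(P+\chi^w-z)^{-1}$. Then
$$
P-z=\big(1-\chi^wG(z)\big)(P+\chi^w-z).
$$
The operator $\chi^w$ is compact and norm continuous in $h$, while $G(z)^*$ is strongly continuous in $h$. So $\chi^wG(z)$ is compact, holomorphic in $z$ and norm continuous in $h$. The assertion follows from the operator version of Rouch\'e's theorem \cite{GS}.

\medskip
\noindent
{\em Proof of Theorem \ref{th2}.} (i) Suppose that $\nu(0,h)$ is not ${\cal O}(h^{\omega-\eps})$ for some $\eps\leq1/2$. Since $F\geq\nu$, we have $F(0,h)\sim c_\delta h^\alpha$ with $\alpha<\omega-\eps$ rational, and $\alpha>0$ because $F(0,h)\to0$. By (\ref{approx}), $\nu/F$ lies between $(1+\delta)^{-1}-o(1)$ and $1$. Hence $\alpha$ does not depend on $\delta$, and letting $\delta\to0$ shows that $h^{-\alpha}\nu(0,h)$ has a finite positive limit.

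(ii) Choose $\eps<\omega-\alpha$. The function $h^{-\alpha}F(h^\alpha z,h)$ has a limit in $[0,\infty]$. By (\ref{approx}),
$$
\limsup h^{-\alpha}\nu(h^\alpha z,h)\leq(1+\delta)\liminf h^{-\alpha}\nu(h^\alpha z,h)+\delta|z|.
$$
So the limit exists, and Theorem \ref{th1} gives its value.

(iii) The functions $z\mapsto h^{-\alpha}\nu(h^\alpha z,h)$ are $1$-Lipschitz. They therefore converge locally uniformly to $\nu_\alpha$, which proves the first assertion. Let $D$ be a closed disc centered at $z_0$ which contains no other point of $\Sigma$. The resolvent of $h^{-\alpha}P$ is uniformly bounded on $\partial D$, while its norm at $z_0$ tends to infinity. By the maximum principle, it has a pole in $D$ for all small $h$. No eigenvalue meets $\partial D$, so their total multiplicity in $D$ is independent of $h$. By the first assertion, they converge to $z_0$. \hfill$\Box$

\medskip
\noindent
{\em Proof of Theorem \ref{th3}.} Here (S) holds, and $\nu(z,h)={\rm dist}(z,{\rm Spec}\,P)$. The Fefferman--Phong inequality gives $\lambda_1\geq-Ch^2$. Testing on $k$ Hermite states near a point where $p$ is small shows that $\lambda_k(h)$ exists and tends to $0$.

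Suppose that $\lambda_k(h)$ is not ${\cal O}(h^{2-\eps})$, for some rational $\eps\leq1/2$. Let $\delta$ be small, take $F$ from Proposition \ref{definable}, and fix a small $z_1>0$. Let $I_h$ be the closure of
$$
\{z\in[h^{2-\eps},z_1]:\ F(z,h)\leq4\delta z\}.
$$
By (\ref{approx}), $I_h$ contains all the eigenvalues in $[h^{2-\eps},z_1]$, and each $z\in I_h$ is within $4\delta z$ of an eigenvalue. For small $h$, $I_h$ is a union of disjoint intervals $[a_i(h),b_i(h)]$ with continuous globally subanalytic endpoints.

Suppose that $\lambda_k(h)\in[a_i(h),b_i(h)]$. Then every $z\in[a_i(h),\lambda_k(h)]$ is within $4\delta z$ of one of $\lambda_1,\dots,\lambda_k$. Each of these $k$ conditions defines an interval of logarithmic length at most $10\delta$. Hence
\begin{equation}\label{pinch}
a_i(h)\leq\lambda_k(h)\leq e^{10k\delta}a_i(h).
\end{equation}
For some $i$, this happens along a sequence on which $\lambda_k/h^{2-\eps}\to\infty$. Then $a_i(h)\sim c_\delta h^\alpha$ with $\alpha<2-\eps$ rational, and $\alpha>0$ since $\lambda_k\to0$. For small $h$, the $i$-th interval is thus separated from the other intervals and from $(-\infty,h^{2-\eps}]$. Since $\lambda_k$ is continuous, it stays in this interval for all small $h$. So (\ref{pinch}) holds for all small $h$. It follows that $\alpha$ does not depend on $\delta$, and letting $\delta\to0$ proves the theorem. \hfill$\Box$

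\appendix
\section{Appendix on Weyl calculus and canonical transformations}

A constant metric is a positive definite quadratic form $g$ on $\R^{2n}$. Its Planck constant is $\sup(g/g^\sigma)^{1/2}$, where $g^\sigma$ is the symplectic dual of $g$. An order function is a function $w>0$ with $w(Z)\leq Cw(Z')(1+g(Z-Z'))^C$. The class $S(w,g)$ consists of the functions whose derivatives of all orders along $g$-unit vectors are ${\cal O}(w)$.

Suppose that the Planck constant is ${\cal O}(\Lambda^{-1})$. We use the following facts from \cite[Sections 18.4--18.6]{Ho3}. Symbols in $S(1,g)$ give bounded operators. The terms of the composition formula gain successive powers of $\Lambda^{-1}$, so the product of two symbols with disjoint supports gains $\Lambda^{-\infty}$. The difference $[a^w,b^w]+i\{a,b\}^w$ gains $\Lambda^{-3}$ relative to the product of the weights. The Fefferman--Phong inequality states that
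$$
0\leq f\in S(\Lambda^2,g)\quad\Longrightarrow\quad f^w\geq-C,
$$
and it implies the sharp G\aa rding inequality. All constants depend only on symbol seminorms and on the constants in the order functions.

If $f\geq0$ has bounded derivatives on a ball, then on any smaller concentric ball
\begin{equation}\label{glaeser}
|f'|\leq Cf^{1/2},\qquad f''(V,V)\geq-Cf^{1/2}|V|^2.
\end{equation}
The first inequality is classical. The second follows, for $|V|=1$, from
$$
0\leq f(Z+tV)+f(Z-tV)\leq2f(Z)+t^2f''(V,V)+Ct^4,
$$
on taking $t$ comparable to $f(Z)^{1/4}$.

In the next two lemmas, $W=(x,\xi)\in\R^{2d}$ and symbols are quantized with a parameter $0<\hbar\leq1$.

\begin{lemma}\label{straight}
Let $f$ be real and bounded in $C^\infty$ near $0$, with $|\nabla f(0)|\geq1/C$. There is a canonical map $\kappa$ with bounded derivatives and $\kappa(0)=0$, such that $f\circ\kappa=f(0)+\xi_1$ on a fixed ball. There is also a unitary operator $V$ such that, for $a\in S(1)$,
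$$
V^*a^wV=a_1^w,\qquad a_1-a\circ\kappa\in\hbar^2S(1),
$$
and $a_1$ is supported in $\kappa^{-1}(\supp a)$ modulo $\hbar^\infty S(1)$.
\end{lemma}

\begin{proof}
After a linear symplectic change of variables, $f-f(0)=\xi_1+\psi$ with $\psi={\cal O}(|W|^2)$. For $0\leq t\leq1$, solve $H_{\xi_1+t\psi}\,q_t=\psi$ near $0$, with $q_t=0$ on $x_1=0$. Then $q_t={\cal O}(|W|^3)$. Cut $q_t$ off to have compact support. Its Hamilton flow $\kappa_t$ fixes $0$, and $(\xi_1+t\psi)\circ\kappa_t$ is independent of $t$ near $0$. Take for $V$ the corresponding propagator and apply Egorov's theorem \cite[Chapter 11]{Zw}. The remainder is ${\cal O}(\hbar^2)$ because the Weyl commutator contains only odd powers of $\hbar$.
\end{proof}

The last lemma is a symplectic version of the approximation of automorphisms by tame ones \cite{An}.

\begin{lemma}\label{tame}
Let $\kappa$ be canonical and bounded in $C^\infty$ near $0$, with $\kappa(0)=0$, and let $M$ be given. There is a polynomial canonical map $\widehat\kappa$, of bounded degree and with bounded coefficients, which has the same jet of order $M$ at $0$ as $\kappa$. There is a tame operator $V$ of bounded complexity such that, for every polynomial $f$ of bounded degree,
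$$
V^*f^wV=(f\circ\widehat\kappa+\hbar^2e)^w.
$$
Here $e$ has bounded degree, and its coefficients are at most a constant times the largest coefficient of $f$.
\end{lemma}

\begin{proof}
After removing the linear part, suppose that $\kappa={\rm id}+{\cal O}(|W|^{j-1})$ with $j\geq3$. Since $\kappa$ is canonical, its term of degree $j-1$ is the Hamilton field of a homogeneous polynomial $q$ of degree $j$. Such polynomials are spanned by the powers $l^j$ of finitely many fixed linear forms $l$. The flow of a multiple of $l^j$ is a shear $(x,\xi)\mapsto(x,\xi+\nabla\varphi(x))$ in suitable linear symplectic coordinates. Composing with finitely many of these flows removes the term of degree $j-1$, and we iterate.

Linear maps are quantized exactly by metaplectic operators, and shears by multiplication by $e^{i\varphi/\hbar}$. Conjugation by the latter is a finite sum of iterated commutators. On polynomials, $i\hbar^{-1}$ times the commutator is the Poisson bracket up to a polynomial multiple of $\hbar^2$. This gives the stated formula.
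\end{proof}

\end{document}
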